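\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\bP}{\mathbf P}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\sh}[1]{[\![#1]\!]}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title{\bf A weighted identity on frequency shells and backward uniqueness for singular stochastic partial differential equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We prove backward uniqueness for the periodic dynamical $\Phi^4_3$ model and for the periodic two-dimensional Navier--Stokes equations driven by space-time white noise. Outside a single null set, any two solutions that agree at some time agree at all earlier times, and a conditional H\"older stability estimate holds. For the $\Phi^4_3$ model it is enough that the two solutions agree, at one time, on a set of positive measure. The proofs rest on a weighted identity whose multiplier depends on the frequency, and on a bound for the random drift on spherical shells in Fourier space.
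\end{abstract}

\noindent{\bf 2020 Mathematics Subject Classification.} Primary 60H17; Secondary 35B60, 35Q30, 35R60.

\medskip
\noindent{\bf Key Words.} Singular stochastic partial differential equations, backward uniqueness, unique continuation, weighted identity, Carleman estimate.

\section{Introduction}

The subject of this paper is a weighted identity for the heat operator, pointwise in time and in frequency, and its use for equations driven by space-time white noise. Uniqueness proofs by exponentially weighted energy estimates go back to Carleman \cite{C}. Lions and Malgrange \cite{LM} used them to show that a solution of a parabolic equation is determined by its final state. This property, called backward uniqueness, was later established for the Navier--Stokes equations and many other nonlinear equations (\cite{BT,G,K}).

We study it for the dynamical $\Phi^4_3$ model, that is, the real stochastic Ginzburg--Landau equation
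\begin{equation}\label{phi}
(\partial_t-\Delta+1)\phi=-\phi^3+\infty\cdot\phi+\xi\qquad\text{on }\T^3,
\end{equation}
and for the Navier--Stokes equations
\begin{equation}\label{ns}
\partial_tu-\Delta u=-\bP\dv(u\otimes u)+\bP\xi\qquad\text{on }\T^2.
\end{equation}
Here $\T^d=\R^d/\Z^d$, $\xi$ is a space-time white noise, and $\bP$ is the orthogonal projection onto divergence-free fields of mean zero. The solutions are distributions and the nonlinear terms have to be renormalized. Both equations are globally well-posed forward in time (\cite{H,MW,JP} and \cite{DD,HR}). The question is whether two different solutions with the same noise can merge in finite time.

After a change of unknown, the difference of two solutions of \eqref{phi} satisfies an equation of the form
\begin{equation}\label{lin}
w_t-\Delta w=b\cdot\nabla w+qw,
\end{equation}
and \eqref{ns} leads to a similar system. In both cases the drift $b$ belongs to the H\"older--Besov space $\cC^{-\beta}$ for every $\beta>0$, but it is not a function. Two examples show why this small loss of regularity matters. We write $e_k(x)=e^{ik\cdot x}$ for $k\in\Gamma=2\pi\Z^d$, and $\hat w(k)$ for Fourier coefficients.

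\medskip
\noindent{\bf Example 1. A bounded drift}

\smallskip
For $\lambda\ge K\ge1$ put
\begin{equation}\label{weight}
N(t)=\lambda e^{K^2t/2},\qquad \ell=N^2/K^2,\qquad\theta=e^{\ell}.
\end{equation}
Then $\ell'=N^2$. If $f=w_t-\Delta w$ and $z=\theta\hat w(k)$, then
\begin{equation}\label{ex1}
2\re\big[(|k|^2-N^2)\bar z\,\theta\hat f(k)\big]
=\big[(|k|^2-N^2)|z|^2\big]'+\big[2(|k|^2-N^2)^2+K^2N^2\big]|z|^2 .
\end{equation}
Since $(|k|^2-N^2)^2+K^2N^2\ge K^2|k|^2/4$, the last term absorbs $f=b\cdot\nabla w$ when $K$ is large compared with $\|b\|_{L^\infty}$. Letting $\lambda\to\infty$ gives backward uniqueness. On the shell $\big||k|-N\big|\le K$, however, the coefficient of $|z|^2$ is only of order $K^2|k|^2$. The argument therefore cannot afford to lose any power of $|k|$.

\medskip
\noindent{\bf Example 2. A drift that is almost bounded}

\smallskip
The following complex-valued example on $\T^2$ is a cascade of modes in the spirit of \cite{Mi}. For $n\ge2$ let $k_n=(2\pi n,0)$ if $n$ is even and $k_n=(0,2\pi n)$ if $n$ is odd. Set $\gamma_n=2\pi^2(2n+1)+n\log^2n$ and $t_2=0$. On $[t_n,t_{n+1})$ take
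$$
w=y_1(t)e_{k_n}+y_2(t)e_{k_{n+1}},\qquad
b=-i\gamma_n\Big(\frac{k_n}{|k_n|^2}\,e_{k_{n+1}-k_n}-\frac{k_{n+1}}{|k_{n+1}|^2}\,e_{k_n-k_{n+1}}\Big).
$$
As $k_n\perp k_{n+1}$, equation \eqref{lin} with $q=0$ becomes
$$
y_1'=-|k_n|^2y_1-\gamma_ny_2,\qquad y_2'=-|k_{n+1}|^2y_2+\gamma_ny_1 .
$$
Start from $y_1>0$, $y_2=0$, and let $t_{n+1}$ be the first zero of $y_1$. In the first quadrant the angular velocity of $(y_1,y_2)$ lies between $n\log^2n$ and $\gamma_n$. Hence $T=\lim t_n$ is finite, and the $n$th step multiplies the amplitude by at most $\exp(-cn/\log^2n)$. Thus $w(t)\to0$ in $C^\infty(\T^2)$ as $t\to T$. On the other hand, $\|b\|_{\cC^{-\beta}}\le C_\beta n^{-\beta}\log^2n$ during the $n$th step. So backward uniqueness can fail for a drift that is bounded in every $\cC^{-\beta}$.

\medskip
These examples indicate that one must control the way in which $b$ couples frequencies of nearly equal length. For stochastic parabolic and Navier--Stokes type equations with spatially regular noise, backward uniqueness was proved by Brze\'zniak and Neklyudov \cite{BN}, L\"u \cite{L}, and Barbu and R\"ockner \cite{BR}; see \cite{BDZZ} for a recent result on the stochastic Burgers equation. Fu and Liu \cite{FL} established a pointwise weighted identity for stochastic operators with complex principal part. They deduced from it backward uniqueness and H\"older stability for linear stochastic Ginzburg--Landau equations driven by one Brownian motion. In all these works the solutions are functions. For renormalized operators, Moench \cite{Mo} proved strong unique continuation for the eigenfunctions of the two-dimensional Anderson Hamiltonian, whose potential does not depend on time. To our knowledge, backward uniqueness has been open for both \eqref{phi} and \eqref{ns}.

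We settle this question in Theorems \ref{tphi} and \ref{tns}: {\it almost surely, the solution maps of \eqref{phi} and \eqref{ns} are injective at all times.} For \eqref{phi} we prove more: {\it two solutions with different initial data can agree at a given positive time only on a set of measure zero.}

We follow the scheme of \cite[Section 4]{FL}, with a weight that depends on time only. The difference is that the auxiliary function in the multiplier is allowed to depend on the frequency. Replacing the factor $|k|^2-N^2$ in \eqref{ex1} by a smoothed sign of $|k|-N$, we obtain a Carleman estimate in which the drift enters only through its compressions to spherical shells. For \eqref{phi} and \eqref{ns} these compressions are random matrices, and we bound them uniformly in the radius of the shell. Several ingredients have predecessors. Compressions to shells appear in the spatial averaging principle of Mallet-Paret and Sell \cite{MS}. Norms weighted by the square root of the symbol were used for Calder\'on's problem by Haberman and Tataru \cite{HT}. Random matrix bounds were used for dispersive equations with random data by Bourgain \cite{B}. The reduction of \eqref{phi} to an equation with a drift is due to Jagannath and Perkowski \cite{JP}.

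Section \ref{s2} contains the weighted identity and the Carleman estimate. In Section \ref{s3} they are applied to deterministic equations with distributional coefficients. Section \ref{s4} treats \eqref{phi} and \eqref{ns}. A moment bound used there is proved in Appendix A.

\section{A weighted identity and a Carleman estimate on frequency shells}\label{s2}

We write $\jb k=(1+|k|^2)^{1/2}$, and $\|\cdot\|$ for the $L^2$ norm and for the operator norm on $L^2$. A function of $k$ is identified with the Fourier multiplier it defines. We use the spaces $H^s$ and $\cC^\alpha=B^\alpha_{\infty,\infty}$ on $\T^d$ and on $\R^d$, and regard $\cC^\alpha(\T^d)$ as a subspace of $\cC^\alpha(\R^d)$. Products are defined by Bony's decomposition. The following estimates are standard (see \cite[Chapter 2]{BCD}):
\begin{align}
\|fg\|_{\cC^{-\beta}}&\le C\|f\|_{\cC^{-\beta}}\|g\|_{\cC^\gamma},&&0<\beta<\gamma,\label{p1}\\
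\|fg\|_{H^{-1/2}}&\le C\|f\|_{\cC^{-\beta}}\|g\|_{H^{1/2}},&&0<\beta<1/2,\label{p2}\\
\|e^{t\Delta}f\|_{\cC^{\alpha+\gamma}}&\le Ct^{-\gamma/2}\|f\|_{\cC^\alpha},&&\gamma\ge0,\ 0<t\le T,\label{p3}\\
\|f(\rho\,\cdot)\|_{\cC^{-\beta}(\R^d)}&\le C\rho^{-\beta}\|f\|_{\cC^{-\beta}(\R^d)},&&\beta>0,\ 0<\rho\le1.\label{p4}
\end{align}
Also, multiplication by an element of $\cC^{3/4}$ is bounded on $H^{1/2}$.

\begin{lemma}\label{lid}
Let $\alpha\in\R$, let $a$ and $\ell$ be real $C^1$ functions on an interval, and let $y$ be absolutely continuous with values in $\mathbb C^n$. Set $\theta=e^\ell$ and $z=\theta y$. Then, almost everywhere,
\begin{equation}\label{id}
2\re\big[a\bar z\cdot\theta(y'+\alpha y)\big]=(a|z|^2)'+B|z|^2,\qquad B=2a(\alpha-\ell')-a'.
\end{equation}
\end{lemma}

\begin{proof}
We have $\theta(y'+\alpha y)=z'+(\alpha-\ell')z$ and $2a\re(\bar z\cdot z')=(a|z|^2)'-a'|z|^2$.
\end{proof}

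Let $N$, $\ell$ and $\theta$ be given by \eqref{weight}, and define the time-dependent multipliers
\begin{equation}\label{mult}
\eta=|k|-N,\qquad\sigma=|k|+N,\qquad m=K+|\eta|.
\end{equation}
The basic estimate of the paper is the following.

\begin{theorem}\label{tcar}
There is an absolute constant $C_0$ with the following property. Let $j\in\{0,1\}$, $K\ge1$ and $\lambda\ge48K$. If $w\in C([0,T];H^{j+1/2}(\T^d))$ and $f=w_t-\Delta w\in L^2(0,T;H^{j-3/2}(\T^d))$, then
\begin{equation}\label{car}
\begin{split}
&\sup_{[0,T]}\theta^2\|\sigma^{j-1/2}w\|^2+\int_0^T\theta^2\|\sigma^jm^{1/2}w\|^2dt\\
&\qquad\le C_0\int_0^T\theta^2\|\sigma^{j-1}m^{-1/2}f\|^2dt+C_0\sum_{t\in\{0,T\}}\theta^2\|\sigma^{j-1/2}w\|^2 .
\end{split}
\end{equation}
\end{theorem}

\begin{remark}
For a weight depending on time only, the multiplier of \cite[Theorem 2.1 and Lemma 4.2]{FL} is $I_1=-\Delta z+(\Phi-\ell')z$, where $\Phi$ is an auxiliary function. Lemma \ref{lid} is that identity, without the It\^o terms, read on one eigenfunction, with $a=\alpha-\ell'+\Phi$. We choose a different $\Phi$ for each eigenvalue.
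\end{remark}

\begin{remark}
In \eqref{car} the gain $m$ is shared equally between $w$ and $f$. A term of $f$ is therefore easy to absorb as soon as either its input frequency or its output frequency is far from the sphere $|k|=N$. In Example 1 all the gain is on the input.
\end{remark}

\noindent{\bf Proof of Theorem \ref{tcar}.} Fix $k\in\Gamma$ and use Lemma \ref{lid} with $\alpha=|k|^2$ and $y=\hat w(\cdot,k)$. Note that $\alpha-\ell'=\eta\sigma$ and $\sigma'=-\eta'=K^2N/2$. There are three steps.

\smallskip
\noindent{\bf Step 1.} Choose $a=\sigma^{2j-1}\eta/m$. The function $\eta\mapsto\eta/(K+|\eta|)$ is $C^1$, with derivative $K/m^2$. Hence
$$
B=\sigma^{2j-1}\Big[\frac{2\sigma\eta^2}{m}+\frac{K^3N}{2m^2}-(2j-1)\frac{K^2N}{2\sigma}\,\frac\eta m\Big].
$$
If $|\eta|\ge K$, then $|\eta|\ge m/2$, and the first term in the bracket is at least $\sigma m/2$. If $|\eta|\le K$, then $K\ge m/2$ and $\sigma\le3N$, and the second term is at least $mN/16\ge\sigma m/48$. The modulus of the third term is at most $K^2/2\le\sigma m/96$, because $\sigma m\ge NK\ge48K^2$. Therefore
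\begin{equation}\label{Blow}
B\ge\sigma^{2j}m/96 .
\end{equation}

\noindent{\bf Step 2.} Since $|a|\le\sigma^{2j-1}$, the left side of \eqref{id} is at most
$$
\tfrac1{192}\sigma^{2j}m|z|^2+192\,\sigma^{2j-2}m^{-1}\theta^2|\hat f|^2 .
$$
Integrate \eqref{id} over $[0,T]$, use \eqref{Blow}, and sum over $k$. This bounds the integral on the left side of \eqref{car}.

\smallskip
\noindent{\bf Step 3.} Now choose $a=\sigma^{2j-1}$. Then $|B|\le\sigma^{2j-1}(2\sigma m+K^2/2)\le3\sigma^{2j}m$, and \eqref{id} gives
$$
(\sigma^{2j-1}|z|^2)'\le4\sigma^{2j}m|z|^2+\sigma^{2j-2}m^{-1}\theta^2|\hat f|^2 .
$$
Integrate over $[0,t]$, sum over $k$, and use Step 2. This bounds the supremum in \eqref{car}.\qed

\section{Applications in uniqueness problems for parabolic equations with distributional coefficients}\label{s3}

This section is deterministic. We first propagate vanishing backward in time, and then in space at a fixed time.

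\subsection{Backward uniqueness under a shell condition}

For a finite set $S\subset\Gamma$, let $\Pi_S$ be the orthogonal projection onto the span of $\{e_k:k\in S\}$. If $b$ is a distribution on $\T^d$, then $\Pi_Sb\Pi_S$ is the operator with matrix $(\hat b(k-k'))_{k,k'\in S}$. Set
$$
S(N,W)=\big\{k\in\Gamma:\big||k|-N\big|\le W\big\},\qquad
\sh b_\kappa=\sup_{N\ge0,\ W\ge1}W^{-\kappa}\,\big\|\Pi_{S(N,W)}\,b\,\Pi_{S(N,W)}\big\| .
$$
For vector fields we take the maximum over the components. Clearly $\sh\cdot_\kappa$ is subadditive, and $\sh b_\kappa\le\|b\|_{L^\infty}$ for $\kappa\ge0$. Besides \eqref{lin}, we consider the system
\begin{equation}\label{lins}
w_t-\Delta w=-\bP\dv(b\otimes w+w\otimes b).
\end{equation}

\begin{theorem}\label{tbu}
Let $\beta,\kappa\in(0,1/2)$ and $b,q\in L^\infty(0,T;\cC^{-\beta}(\T^d))$. Assume that
$$
\sh{b(t)}_\kappa+\|q(t)\|_{\cC^{-\beta}}\le A\qquad\text{for a.e. }t\in(0,T).
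$$
Let $w\in C([0,T];H^{j+1/2}(\T^d))$ solve \eqref{lin} if $j=1$, and \eqref{lins} if $j=0$. Put $E(t)=\|w(t)\|_{H^{j-1/2}}$. For every $t_0\in(0,T)$ there are $C>0$ and $\tau\in(0,1)$, depending only on $d,\beta,\kappa,A,t_0$ and $T$, such that
\begin{equation}\label{hold}
E(t_0)\le C\big(E(0)+E(T)\big)^{1-\tau}E(T)^\tau .
\end{equation}
\end{theorem}

\begin{remark}
The theorem allows complex coefficients. By Example 2, the bound on $\sh b_\kappa$ cannot be dropped, however small $\beta$ is.
\end{remark}

\noindent{\bf Proof of Theorem \ref{tbu}.} Let $K\ge1$ and $\lambda\ge48K$. In the first two steps $t$ is fixed, and the constants do not depend on $K$, $\lambda$ or $t$.

\smallskip
\noindent{\bf Step 1.} We claim that every component of $b$, denoted again by $b$, satisfies
\begin{equation}\label{bm}
\|m^{-1/2}(bf)\|\le CAK^{-1/2}\|m^{1/2}f\|,\qquad f\in H^{1/2}.
\end{equation}
Let $f$ and $g$ be trigonometric polynomials. For $n\ge0$ let $f_n$ and $g_n$ be their parts with frequencies in $\{2^nK\le m<2^{n+1}K\}$. Both $f_n$ and $g_{n'}$ have their frequencies in $S(N,2^{n+n'+1}K)$. Thus
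$$
|\jb{bf_n,g_{n'}}|\le A(2^{n+n'+1}K)^\kappa\|f_n\|\|g_{n'}\|
\le2AK^{\kappa-1}2^{(n+n')(\kappa-1/2)}\|m^{1/2}f\|\|m^{1/2}g\| .
$$
Since $\kappa<1/2$, we may sum over $n$ and $n'$, and \eqref{bm} follows by duality. It extends to all $f\in H^{1/2}$ by \eqref{p2} and density.

\smallskip
\noindent{\bf Step 2.} We have $\jb k\le\sigma\le|\eta|+2N\le2Nm/K$ and $N\jb k\le\sigma^2\le\sigma^2m/K$. If $j=1$, these inequalities and \eqref{p2} give
$$
\|m^{-1/2}(qw)\|^2\le\frac{2N}K\|qw\|_{H^{-1/2}}^2\le\frac{CA^2N}K\|w\|_{H^{1/2}}^2\le\frac{CA^2}{K^2}\|\sigma m^{1/2}w\|^2 .
$$
For $j=1$ apply \eqref{bm} to the components of $\nabla w$, and use $|k|\le\sigma$. For $j=0$ apply it to the components of $w$, and use that $\sigma^{-1}\bP\dv$ is a Fourier multiplier of norm at most one. In both cases we obtain
\begin{equation}\label{abs}
\|\sigma^{j-1}m^{-1/2}(w_t-\Delta w)\|^2\le C_1A^2K^{-1}\|\sigma^jm^{1/2}w\|^2,
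\end{equation}
with $C_1=C_1(d,\beta,\kappa)$.

\smallskip
\noindent{\bf Step 3.} Fix $K=1+C_0C_1A^2$. By \eqref{abs}, the integral on the right side of \eqref{car} is absorbed by the one on the left. Moreover $\jb k\le\sigma\le C\lambda\jb k$ on $[0,T]$. Hence
$$
\theta(t_0)E(t_0)\le C\lambda^{1/2}\big[\theta(0)E(0)+\theta(T)E(T)\big].
$$
As $\ell(t)=\lambda^2K^{-2}e^{K^2t}$, there are $c_1,c_2>0$ such that
$$
E(t_0)\le C\big[e^{-c_1\lambda^2}E(0)+e^{c_2\lambda^2}E(T)\big]\qquad\text{for all }\lambda\ge48K .
$$
If $E(T)=0$, let $\lambda\to\infty$. Otherwise take
$$
\lambda^2=(48K)^2+\frac1{c_1+c_2}\log\frac{E(0)+E(T)}{E(T)} .
$$
This proves \eqref{hold} with $\tau=c_1/(c_1+c_2)$.\qed

\subsection{Unique continuation at a fixed time}

No shell condition is needed for the next result. We apply Lemma \ref{lid} to the eigenfunctions of the Hermite operator. For coefficients that are functions, Gaussian weights with a convex correction in time are classical (\cite{EF,KT}), and the passage from vanishing in space to vanishing in space-time is due to Alessandrini and Vessella \cite{AV}.

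\begin{theorem}\label{tuc}
Let $\beta\in(0,1/2)$, $\gamma\in(3/2,2)$ and $b,q\in C([0,T];\cC^{-\beta}(\R^d))$. Let $w\in C([0,T];\cC^\gamma(\R^d))$ solve \eqref{lin}, and suppose that $w(T,\cdot)\not\equiv0$. Then the zero set of $w(T,\cdot)$ has Lebesgue measure zero. Moreover, there is no point $x_0$ such that $w(T,x)=O(|x-x_0|^p)$ as $x\to x_0$ for every $p$.
\end{theorem}

\noindent{\bf Proof.} Fix $x_0\in\R^d$; after a translation, $x_0=0$. The function
$$
\mu(\rho)=\sup\big\{|w(t,x)|:|x|\le\rho,\ \max(0,T-\rho^2)\le t\le T\big\},\qquad\rho>0,
$$
is bounded and continuous. In Steps 1--3 we show that
\begin{equation}\label{fin}
\sup_{\rho>0}\rho^{-p}\mu(\rho)=\infty\qquad\text{for some integer }p\ge1 .
\end{equation}
In Step 4 we deduce the theorem from \eqref{fin}.

\smallskip
\noindent{\bf Step 1.} Fix $R\ge1$ and let $\lambda\ge\max(d,4R,R/T)$. The constants $C$ below may depend on $R$, but not on $\lambda$ or $r$. For $r\ge0$ and $y\in\R^d$ put
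$$
s=\frac R\lambda e^{-4r},\qquad\rho=2\sqrt s\le1,\qquad U(r,y)=e^{-|y|^2/2}\,w(T-s,\rho y).
$$
Let $D=\nabla+y$ and $\cH=D^*D=-\Delta+|y|^2-d$. By the chain rule,
$$
U_r+\cH U=f,\qquad f=\rho\,b(T-s,\rho y)\cdot DU+\rho^2q(T-s,\rho y)\,U .
$$
Set $\Lambda=(\cH+\lambda)^{1/2}$. The domain of $\Lambda^{3/2}$ is $\{F\in H^{3/2}:|y|^{3/2}F\in L^2\}$. Since $\gamma>3/2$, the norm $\|\Lambda^{3/2}U(r)\|$ is bounded in $r$ for each $\lambda$. Since $w$ and $\nabla w$ are bounded, $\|U\|\le C$ and $\|\Lambda U\|^2=\|DU\|^2+\lambda\|U\|^2\le C\lambda$. Hence
\begin{equation}\label{bdry}
\|\Lambda^{1/2}U\|^2\le\|U\|\|\Lambda U\|\le C\lambda^{1/2}\|U\| .
\end{equation}

Let $J=(\lambda-\Delta)^{1/2}$. Apply \eqref{p2} in the variable $\sqrt\lambda\,y$, and use \eqref{p4} with $\rho/\sqrt\lambda$ in place of $\rho$. For $c\in\cC^{-\beta}$ this gives
$$
\|J^{-1/2}(c(\rho\,\cdot)F)\|\le C\lambda^{-1/2}(\rho/\sqrt\lambda)^{-\beta}\|c\|_{\cC^{-\beta}}\|J^{1/2}F\| .
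$$
We have $J^2\le2\Lambda^2$ as quadratic forms. By interpolation and duality, the last estimate therefore holds with $\Lambda$ in place of $J$. Each component of $D$ lowers the eigenvalues of $\cH$ by $2$, so $\|\Lambda^{1/2}DU\|\le\|\Lambda^{3/2}U\|$. It follows that
\begin{equation}\label{fest}
\|\Lambda^{-1/2}f\|^2\le C(\rho^2/\lambda)^{1-\beta}\|\Lambda^{3/2}U\|^2\le C\lambda^{2\beta-2}e^{-r}\|\Lambda^{3/2}U\|^2 .
\end{equation}

\noindent{\bf Step 2.} Apply Lemma \ref{lid}, in the variable $r$, to the coefficient of $U$ along a Hermite function with eigenvalue $\alpha\ge0$. Choose
$$
\ell(r)=\lambda(2r-1+e^{-r}),\qquad a=(\alpha-\ell')(\alpha+\lambda)^{-1/2}.
$$
Then $\ell(0)=0$, $\lambda\le\ell'\le2\lambda$, $|a|\le2(\alpha+\lambda)^{1/2}$, and
$$
B=(\alpha+\lambda)^{-1/2}\big[2(\alpha-\ell')^2+\lambda e^{-r}\big].
$$
If $\tilde f$ is the corresponding coefficient of $f$, the left side of \eqref{id} is at most $(\alpha+\lambda)^{-1/2}[(\alpha-\ell')^2|z|^2+\theta^2|\tilde f|^2]$. Furthermore $(\alpha+\lambda)^2\le2(\alpha-\ell')^2+18\lambda^2$, so that
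$$
(\alpha-\ell')^2+\lambda e^{-r}\ge\frac{e^{-r}}{18\lambda}(\alpha+\lambda)^2 .
$$
Integrating over $[0,r_1]$ and summing over the Hermite basis, we get
\begin{equation}\label{carh}
\frac1{18\lambda}\int_0^{r_1}e^{-r}\theta^2\|\Lambda^{3/2}U\|^2dr\le\int_0^{r_1}\theta^2\|\Lambda^{-1/2}f\|^2dr+2\sum_{r\in\{0,r_1\}}\theta^2\|\Lambda^{1/2}U\|^2 .
\end{equation}
We have $2\beta-2<-1$. By \eqref{fest}, for large $\lambda$ the integral on the right is at most half of the left side.

\smallskip
\noindent{\bf Step 3.} Suppose that \eqref{fin} fails. Then $|w(T-s,\rho y)|\le\mu(\rho(1+|y|))\le C_p\rho^p(1+|y|)^p$, and so $\|U(r)\|\le C_p'e^{-2pr}$, for every $p$. Since $\theta\le e^{2\lambda r}$, \eqref{bdry} shows that the term at $r_1$ in \eqref{carh} tends to zero as $r_1\to\infty$. The term at $0$ is at most $C\lambda^{1/2}$. On $[1,2]$ we have $\theta\ge e^\lambda$, and $\|\Lambda^{3/2}U\|^2\ge\lambda^{3/2}\|U\|^2$. Therefore
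$$
\int_1^2\|U(r)\|^2dr\le Ce^{-2\lambda}.
$$
Thus, for some $r\in[1,2]$,
$$
\int_{\R^d}e^{-|x|^2/\rho^2}|w(T-s,x)|^2dx=\rho^d\|U(r)\|^2\le Ce^{-2\lambda}.
$$
Here $\rho^2\ge e^{-8}R/\lambda$ and $s\le R/\lambda$. Hence the integral of $|w(T-s,\cdot)|^2$ over the ball $\{|x|^2\le e^{-8}R\}$ is at most $Ce^{-\lambda}$. Letting $\lambda\to\infty$, we see that $w(T,\cdot)$ vanishes on this ball. As $R$ is arbitrary, $w(T,\cdot)\equiv0$, a contradiction. This proves \eqref{fin}.

\smallskip
\noindent{\bf Step 4.} Take $p$ as in \eqref{fin}. Let $\rho_n$ maximize $\rho^{-p}\mu(\rho)$ on $[1/n,\infty)$, and put $c_n=\mu(\rho_n)$. Then $\rho_n^{-p}c_n\to\infty$, and hence $\rho_n\to0$. Also $\mu(L\rho_n)\le L^pc_n$ for $L\ge1$. The functions
$$
w_n(t,x)=c_n^{-1}w(T+\rho_n^2t,\rho_nx),\qquad-T\rho_n^{-2}\le t\le0,
$$
therefore satisfy
\begin{equation}\label{grow}
|w_n(t,x)|\le(1+|x|+|t|^{1/2})^p,\qquad\sup_{|x|\le1,\ -1\le t\le0}|w_n|=1
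\end{equation}
for large $n$. They solve \eqref{lin} with coefficients $b_n,q_n$ which, by \eqref{p4}, are $O(\rho_n^{1-\beta})$ in $\cC^{-\beta}$ uniformly in $t$.

Let $\zeta=\jb x^{-p}$ and $y_n=\zeta w_n$. Then
\begin{equation}\label{yn}
(\partial_t-\Delta)y_n=\Big(b_n-\frac{2\nabla\zeta}\zeta\Big)\cdot\nabla y_n+\Big(q_n-b_n\cdot\frac{\nabla\zeta}\zeta+\zeta\Delta(\zeta^{-1})\Big)y_n,
\end{equation}
and these coefficients are bounded in $\cC^{-\beta}$ uniformly in $n$ and $t$. Fix $L>1$. By Duhamel's formula, \eqref{p1}, \eqref{p3} and \eqref{grow}, for large $n$ and $-L<t\le0$,
$$
\|y_n(t)\|_{\cC^{3/2}}\le C_L(t+L)^{-3/4}+C_L\int_{-L}^t(t-t')^{-3/4-\beta/2}\|y_n(t')\|_{\cC^{3/2}}\,dt' .
$$
Since $3/4+\beta/2<1$, the singular Gronwall inequality \cite[Lemma 7.1.1]{He} bounds $y_n$ in $C([1-L,0];\cC^{3/2})$ uniformly in $n$. By \eqref{yn}, $\partial_ty_n$ is then bounded in $\cC^{-1/2}$ on the same interval. By interpolation, the functions $y_n$ are equicontinuous there.

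Along a subsequence, $w_n$ thus converges locally uniformly on $(-\infty,0]\times\R^d$ to a function $P$. The terms of \eqref{yn} that contain $b_n$ or $q_n$ tend to zero in $\cC^{-\beta}$, so $P_t=\Delta P$. By \eqref{grow} and the interior derivative estimates for the heat equation, $P$ is a nonzero polynomial. Since $P(t,\cdot)=\sum_{i\ge0}t^i\Delta^iP(0,\cdot)/i!$, the polynomial $P(0,\cdot)$ is nonzero as well.

It follows that $\sup_{|x|\le\rho_n}|w(T,x)|\ge\rho_n^p$ for large $n$ in the subsequence. So $w(T,\cdot)$ does not vanish to infinite order at $x_0$. Moreover $P(0,x)\neq0$ for almost every $x$. By dominated convergence, the proportion of the ball $\{|x|\le\rho_n\}$ on which $w(T,\cdot)$ vanishes tends to zero. As $x_0$ was arbitrary, the zero set of $w(T,\cdot)$ has no point of density one, and so it has measure zero.\qed

\section{Applications in inverse problems for singular stochastic partial differential equations}\label{s4}

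We now consider, for \eqref{phi} and \eqref{ns}, the problem of determining the earlier states of a solution from its state at time $T$, the noise being given.

\subsection{Main results}

We first recall the two solution theories. Below, $\varepsilon>0$ is arbitrarily small, and all regularity statements hold almost surely for every $T$.

For \eqref{phi}, let $Z$ be the stationary solution of $(\partial_t-\Delta+1)Z=\xi$ on $\T^3$, let $Z^{:2:}\in C([0,T];\cC^{-1-\varepsilon})$ be its Wick square, and put
$$
h(t)=\int_0^te^{(t-s)(\Delta-1)}Z^{:2:}(s)\,ds,\qquad h\in C([0,T];\cC^{1-\varepsilon}).
$$
By \cite[Section 2]{JP}, there are fields $F,Z_0,Z_1,Z_2\in C([0,T];\cC^{-1/2-\varepsilon})$, depending only on the noise, such that the renormalized solution of \eqref{phi} is $\phi=F+e^{-3h}v$, where
\begin{equation}\label{jp}
(\partial_t-\Delta+1)v=-6\nabla h\cdot\nabla v-e^{-6h}v^3+Z_2v^2+Z_1v+Z_0 .
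\end{equation}
For each $v(0)=\phi(0)-Z(0)\in\cC^{3/2-\varepsilon}$, this equation has a unique global solution, continuous with values in $\cC^{3/2-\varepsilon}$ (\cite[Theorems 2.1 and 3.1]{JP}).

For \eqref{ns}, let $X\in C([0,T];\cC^{-\varepsilon})$ solve $\partial_tX-\Delta X=\bP\xi$ on $\T^2$, with $X(0)=0$. Following \cite{DD}, one writes $u=X+v$, where
\begin{equation}\label{dpd}
v_t-\Delta v=-\bP\dv\big(v\otimes v+v\otimes X+X\otimes v+{:}X\otimes X{:}\big).
\end{equation}
By \cite[Section 2]{HR}, outside one null set this equation has a unique global mild solution for every $u(0)\in\cC^{-1+\varepsilon}$ with $\bP u(0)=u(0)$. For $t>0$, $v$ is continuous with values in $\cC^\gamma$ for some $\gamma>0$.

The following definition includes all these solutions. It asks for no regularity of the initial data.

\begin{definition}
Fix a realization of the noise. A solution of \eqref{phi} on $[0,T]$ is a function $\phi=F+e^{-3h}v\in C([0,T];\mathcal D'(\T^3))$ such that $v\in C((0,T];\cC^{5/4})$ satisfies \eqref{jp} for $t>0$. A solution of \eqref{ns} on $[0,T]$ is a function $u=X+v\in C([0,T];\mathcal D'(\T^2))$ such that $v\in C((0,T];\cC^\gamma)$, for some $\gamma>0$, satisfies \eqref{dpd} for $t>0$.
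\end{definition}

The difference of two solutions of \eqref{phi} is $e^{-3h}(v_1-v_2)$, which is a continuous function for $t>0$. It therefore makes sense to ask at which points two solutions agree.

\begin{theorem}\label{tphi}
Almost surely, the following holds for every $T>0$ and all solutions $\phi_1,\phi_2$ of \eqref{phi} on $[0,T]$.

{\rm(i)} For each $t_0\in(0,T)$ there are $C>0$ and $\tau\in(0,1)$ such that
$$
\|\phi_1(t_0)-\phi_2(t_0)\|_{H^{1/2}}\le C\|\phi_1(T)-\phi_2(T)\|_{H^{1/2}}^\tau .
$$
They depend only on the realization of the noise, on $t_0$ and $T$, and on a bound for $v_1,v_2$ in $C([t_0/4,T];\cC^{5/4})$.

{\rm(ii)} If $\phi_1(T)-\phi_2(T)$ vanishes on a set of positive Lebesgue measure, or vanishes to infinite order at one point, then $\phi_1=\phi_2$ on $[0,T]$.
\end{theorem}

\begin{theorem}\label{tns}
Almost surely, the following holds for every $T>0$ and all solutions $u_1,u_2$ of \eqref{ns} on $[0,T]$. For each $t_0\in(0,T)$ there are $C>0$ and $\tau\in(0,1)$ such that
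$$
\|u_1(t_0)-u_2(t_0)\|_{H^{-1/2}}\le C\|u_1(T)-u_2(T)\|_{H^{-1/2}}^\tau .
$$
They depend only on the realization of the noise, on $t_0$, $T$ and $\gamma$, and on a bound for $v_1,v_2$ in $C([t_0/2,T];\cC^\gamma)$. In particular, $u_1(T)=u_2(T)$ implies $u_1=u_2$ on $[0,T]$.
\end{theorem}

\begin{remark}
The exceptional set depends on the noise alone. The initial data, the time $T$ and the set in Theorem \ref{tphi}{\rm(ii)} may depend on the realization in any way, and no adaptedness is required.
\end{remark}

\subsection{A shell estimate for the random drifts}

\begin{proposition}\label{pshell}
Let $b$ be a component of $X$ (with $d=2$) or of $\nabla h$ (with $d=3$). Almost surely, $\sup_{0\le t\le T}\sh{b(t)}_\kappa<\infty$ for all $T>0$ and $\kappa>0$.
\end{proposition}

For $M\in\{1,2,4,\dots\}$, let $b_M$ be the part of $b$ with frequencies in $\mathcal A_M=\{k\in\Gamma:M\le\jb k<2M\}$, and let $Q_M=\Gamma\cap[-4M,4M]^d$. We need the following lemma, which is proved in Appendix A.

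\begin{lemma}\label{lmom}
For every integer $p\ge1$ there is a constant $C_p$ such that, for all $t\ge0$, all $M$, and every set $S\subset Q_M$ with $n$ elements,
$$
\E\|\Pi_Sb_M(t)\Pi_S\|^{2p}\le C_p\,n\,\big(n^{1/d}/M\big)^{2p}.
$$
\end{lemma}

\noindent{\bf Proof of Proposition \ref{pshell}.} It suffices to treat one $T$ and one $\kappa\in(0,1/d)$. There are infinitely many shells, but we show that at the scale $M$ only polynomially many matrices occur.

\smallskip
\noindent{\bf Step 1.} Partition $\R^d$ into half-open cubes of side $2M$. Multiplication by $b_M$ couples only frequencies in equal or adjacent cubes. The lattice points of two such cubes lie in $c+Q_M$ for some $c\in\Gamma$. Also, the norm of $\Pi_Sb_M\Pi_S$ increases with $S$ and does not change when $S$ is translated. By the Cauchy--Schwarz inequality,
\begin{equation}\label{loc}
\|\Pi_{S(N,W)}b_M\Pi_{S(N,W)}\|\le3^d\sup\big\{\|\Pi_Sb_M\Pi_S\|:S=Q_M\cap(S(N,W)-c),\ c\in\Gamma\big\}.
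\end{equation}
The part of any sphere that lies in a cube of side $L$ has area at most $CL^{d-1}$. Comparing with the volume of the unit cubes centered at the points of $S$, we find that each set $S$ in \eqref{loc} satisfies
\begin{equation}\label{card}
\#S\le CM^{d-1}\min(W,M).
\end{equation}

Let $\mathcal S_M$ be the family of all these sets, as $c$, $N$ and $W$ vary. Each of them is the trace on $Q_M$ of the difference of two balls. Balls in $\R^d$ have Vapnik--Chervonenkis dimension $d+1$ (\cite{D}). By Sauer's lemma \cite{S}, they cut out at most $(\#Q_M+1)^{d+1}$ subsets of $Q_M$. Hence $\#\mathcal S_M\le CM^{2d(d+1)}$.

\smallskip
\noindent{\bf Step 2.} By Lemma \ref{lmom} and Markov's inequality, for each $t$ and each $S\in\mathcal S_M$ the inequality
\begin{equation}\label{good}
\|\Pi_Sb_M(t)\Pi_S\|\le M^{\kappa-1}(\#S)^{1/d}
\end{equation}
fails with probability at most $C_pM^{d-2p\kappa}$. Choose $p$ large and apply the Borel--Cantelli lemma. Almost surely, for all sufficiently large $M$, \eqref{good} holds for all $S\in\mathcal S_M$ and all $t\in[0,T]\cap M^{-21}\Z$.

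To pass to all times, we use that almost surely
\begin{equation}\label{time}
|\hat b(t,k)-\hat b(s,k)|\le C\jb k^3|t-s|^{1/3},\qquad s,t\in[0,T],\ k\in\Gamma,
\end{equation}
with a random constant $C$. For $\nabla h$ this holds because $\partial_th=(\Delta-1)h+Z^{:2:}$ is bounded in $\cC^{-2}$. For $X$ it holds because $\Delta X$ is bounded in $\cC^{-3}$, while $X-\int_0^\cdot\Delta X\,ds$ is a Wiener process in $H^{-2}(\T^2)$. If $|t-s|\le M^{-21}$, then \eqref{time} gives
$$
\|b_M(t)-b_M(s)\|_{L^\infty}\le CM^{d+3-7}\le CM^{-1}.
$$

\noindent{\bf Step 3.} Combining this with \eqref{loc}--\eqref{good}, we obtain a random constant $C$ such that
$$
\|\Pi_{S(N,W)}b_M(t)\Pi_{S(N,W)}\|\le CM^\kappa\min(1,W/M)^{1/d}
$$
for all $t\in[0,T]$, $N\ge0$, $W\ge1$ and all large $M$. The finitely many remaining $M$ are included by enlarging $C$, since each $b_M$ is bounded on $[0,T]\times\T^d$. As $0<\kappa<1/d$, the sum of the right side over dyadic $M$ is at most $CW^\kappa$.\qed

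\subsection{Proofs of Theorems \ref{tphi} and \ref{tns}}

We fix a realization for which the regularity statements of Section 4.1 and the conclusion of Proposition \ref{pshell} hold.

\medskip
\noindent{\bf Proof of Theorem \ref{tphi}.} Fix $t_0\in(0,T)$ and put $I=[t_0/4,T]$. There are two steps.

\smallskip
\noindent{\bf Step 1.} By \eqref{jp}, $y=v_1-v_2$ satisfies $y_t-\Delta y=-6\nabla h\cdot\nabla y+Vy$ on $I$, where
$$
V=-1-e^{-6h}(v_1^2+v_1v_2+v_2^2)+Z_2(v_1+v_2)+Z_1\in C(I;\cC^{-2/3}).
$$
This potential is too rough for Section \ref{s3}, and we remove it by a second exponential transformation. Set
$$
g(t)=\int_{t_0/4}^te^{(t-s)\Delta}V(s)\,ds,\qquad w=e^{-g}y=e^{3h-g}(\phi_1-\phi_2).
$$
By \eqref{p3} and their equations, $g$ and $y$ belong to $C(I;\cC^{5/4})\cap C^1(I;\cC^{-3/4})$. Since $5/4>3/4$, the chain rule and the product rule apply to them, by mollification and \eqref{p1}. We find that $w\in C(I;\cC^{5/4})$ solves \eqref{lin} with
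$$
b=2\nabla g-6\nabla h,\qquad q=|\nabla g|^2-6\nabla h\cdot\nabla g .
$$
By \eqref{p1}, the distributions $b$, $q$ and $b\cdot\nabla w+qw$ belong to $C(I;\cC^{-1/8})$. Duhamel's formula and \eqref{p3} then give
$$
w\in C([t_0/2,T];\cC^{7/4})\subset C([t_0/2,T];H^{3/2}).
$$
By Proposition \ref{pshell}, $\sh b_{1/4}\le2\|\nabla g\|_{L^\infty}+6\sh{\nabla h}_{1/4}$ is bounded on $I$.

\smallskip
\noindent{\bf Step 2.} Apply Theorem \ref{tbu} on $[t_0/2,T]$ with $j=1$, $\beta=1/8$ and $\kappa=1/4$. The functions $e^{\pm(3h-g)}$ are bounded in $\cC^{3/4}$, so the $H^{1/2}$ norms of $w(t)$ and of $\phi_1(t)-\phi_2(t)$ are comparable. All the bounds used, including the one on $E(t_0/2)+E(T)$, depend only on the quantities listed in (i). This proves (i).

Under either hypothesis of (ii), $w(T,\cdot)$ has the same vanishing property, because $e^{3h-g}$ is bounded. Theorem \ref{tuc}, applied on $[t_0/2,T]$ to the periodic extensions, gives $w(T,\cdot)\equiv0$. Thus $\phi_1(T)=\phi_2(T)$. By (i), $\phi_1(t)=\phi_2(t)$ for every $t\in(0,T)$, and by continuity also for $t=0$.\qed

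\medskip
\noindent{\bf Proof of Theorem \ref{tns}.} By \eqref{dpd}, $w=u_1-u_2=v_1-v_2$ solves \eqref{lins} for $t>0$, with $b=X+(v_1+v_2)/2$. Take $0<\beta<\min(\gamma,1/4)$. By \eqref{p1}, the right side of \eqref{lins} belongs to $C((0,T];\cC^{-1-\beta})$. Duhamel's formula and \eqref{p3} give
$$
w\in C([t_0/2,T];\cC^{2/3})\subset C([t_0/2,T];H^{1/2}).
$$
By Proposition \ref{pshell}, $\sh b_{1/4}\le\sh X_{1/4}+\|v_1\|_{L^\infty}+\|v_2\|_{L^\infty}$ is bounded on $[t_0/2,T]$. Theorem \ref{tbu}, with $j=0$, $q=0$ and $\kappa=1/4$, gives the estimate. The last assertion follows because $t_0$ is arbitrary and the solutions are continuous at $t=0$.\qed

\section{Appendix A}

\noindent{\bf Proof of Lemma \ref{lmom}.} We use the trace method. Since $b$ is real and $\mathcal A_M=-\mathcal A_M$, the operator $G=\Pi_Sb_M(t)\Pi_S$ is self-adjoint. Hence
\begin{equation}\label{tr}
\E\|G\|^{2p}\le\E\operatorname{tr}G^{2p}\le\sum_{k_0,\dots,k_{2p}\in S}\Big|\E\prod_{i=1}^{2p}\hat b_M(t,k_{i-1}-k_i)\Big| ,
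\end{equation}
where we have dropped the constraint $k_{2p}=k_0$.

\smallskip
\noindent{\bf Step 1.} Let $b$ be a component of $X$. Its Fourier coefficients are centered and jointly Gaussian, and
$$
|\E\,\hat b_M(t,l)\hat b_M(t,l')|\le M^{-2}\,\mathbf 1_{\{l+l'=0\}} .
$$
By Wick's formula, the expectation on the right side of \eqref{tr} is a sum over the pairings of $\{1,\dots,2p\}$. Fix a pairing. In a nonzero term, $k_i$ is determined by $k_0,\dots,k_{i-1}$ whenever $i$ is the larger element of its pair. So there are at most $n^{p+1}$ nonzero terms, each of modulus at most $M^{-2p}$. This proves the lemma for $d=2$.

\smallskip
\noindent{\bf Step 2.} Let $b$ be a component of $\nabla h$. Then $\hat b(t,k)$ is the integral in $s$ of $\widehat{Z^{:2:}}(s,k)$ against a deterministic kernel of $L^1$ norm at most $|k|\jb k^{-2}$. This is at most $M^{-1}$ for $k\in\mathcal A_M$. Moreover,
$$
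\widehat{Z^{:2:}}(s,k)=\sum_{l+l'=k}{:}\hat Z(s,l)\hat Z(s,l'){:}\,,\qquad
|\E\,\hat Z(s,l)\hat Z(s',l')|\le\jb l^{-2}\,\mathbf 1_{\{l+l'=0\}},
$$
where the series converges in all moments.

Give each index $i\in\{1,\dots,2p\}$ two legs. By Wick's formula, the right side of \eqref{tr} is at most $M^{-2p}\sum_\pi\Sigma_\pi$. Here $\pi$ runs over the pairings of the $4p$ legs in which no two legs of the same index are paired. The sum $\Sigma_\pi$ runs over $k_0,\dots,k_{2p}\in S$ with all $k_{i-1}-k_i\in\mathcal A_M$, and over the assignments of frequencies in $\Gamma$ to the legs such that
\begin{itemize}
\item paired legs carry opposite frequencies;
\item the two frequencies at the index $i$ add up to $k_{i-1}-k_i$.
\end{itemize}
The summand is the product of one factor $\jb l^{-2}$ for each pair with frequencies $\pm l$.

\smallskip
\noindent{\bf Step 3.} Fix $\pi$. Call a leg {\it new} if its partner belongs to a larger index, and attach each factor $\jb l^{-2}$ to the new leg of its pair. There are $2p$ new legs. For $i=2p,2p-1,\dots,1$ in turn, we sum over $k_i$ and over the frequencies of the new legs at $i$, with all variables of smaller index fixed. The frequencies of the other legs at $i$ are then fixed too. Three cases occur.

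If $i$ has no new leg, then $k_i$ is determined, and the sum is at most $1$.

If $i$ has one new leg, its frequency $l$ is an injective function of $k_i\in S$. So we sum $\jb l^{-2}$ over at most $n$ distinct points of $\Gamma$. Treating $|l|\le n^{1/3}$ and $|l|>n^{1/3}$ separately, we see that the sum is at most $Cn^{1/3}$.

If $i$ has two new legs, we use the three-dimensional convolution estimate $\sum_l\jb l^{-2}\jb{k-l}^{-2}\le C\jb k^{-1}$ with $k=k_{i-1}-k_i\in\mathcal A_M$. The sum is at most $Cn/M$. This is at most $Cn^{2/3}$, because $n\le\#Q_M\le CM^3$.

In every case the sum is at most $Cn^{\nu/3}$, where $\nu$ is the number of new legs at $i$, uniformly in the fixed variables. Summing finally over $k_0$, we get $\Sigma_\pi\le C_p\,n\cdot n^{2p/3}$. This proves the lemma for $d=3$.\qed

\end{document}
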